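\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newcommand{\ku}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sn}{\mathbb S}
\newcommand{\ot}{\otimes}
\newcommand{\BV}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\Cb}{\mathcal C^{\bullet\bullet}}
\newcommand{\bc}{\mathbf c}
\newcommand{\fM}{\mathsf M}
\newcommand{\fL}{\mathsf L}
\newcommand{\yd}{{}^{\Gamma}_{\Gamma}\mathcal{YD}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Irr}{\operatorname{Irr}}
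\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
\newtheorem{lema}{Lemma}[section]
\newtheorem{theorem}[lema]{Theorem}
\newtheorem{cor}[lema]{Corollary}
\newtheorem{prop}[lema]{Proposition}

\begin{document}

\title[Small quantum groups and character sheaves]{Small quantum groups at symmetric groups\\ and character sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a geometric model for the representations of the Drinfeld doubles of the bosonizations of the Nichols algebras of transpositions in $\Sn_3$, $\Sn_4$ and $\Sn_5$. The triangulated category generated by their Verma modules is equivalent to the graded derived category of unipotent character sheaves in the largest family of $G_2$, $F_4$ and $E_8$, respectively. Simple character sheaves become Verma modules and convolution becomes the tensor product. It follows that the characters of the simple modules are determined by explicit complexes on these exceptional groups.
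\end{abstract}

\maketitle

\section{Introduction}

We study the Drinfeld doubles $D(V)$ of the bosonizations $\BV(V)\#\ku\Sn_n$, where $\BV(V)$ is a Nichols algebra of Fomin--Kirillov type \cite{FK,MS}. In the language of Garc\'ia and Vay \cite{GV}, these are small quantum groups whose torus is a symmetric group. The algebra $\BV(V)$ has dimension $12$, $576$ and $8294400$ for $n=3,4,5$, and it is infinite-dimensional for $n\geq6$ \cite{AAHLRV}.

The simple modules of such a double are the heads of its Verma modules. The main problem, as formulated in \cite{GV}, is to find their characters. It was solved there for the dihedral groups $\mathbb D_{4t}$, $t\geq3$, where $\BV(V)$ is an exterior algebra, and in \cite{PV} for $\Sn_3$. Both solutions rest on computations inside Verma modules, which are impractical for $\Sn_5$. For the usual small quantum groups, much of the theory is explained by equivalences with categories of sheaves \cite{BFS,ABG}. We prove such an equivalence for $\Sn_3$, $\Sn_4$ and $\Sn_5$.

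The sheaves live on the groups $G=G_2$, $F_4$, $E_8$. By work of Lusztig \cite{L2} and of Bezrukavnikov, Finkelberg and Ostrik \cite{BFO1,BFO2}, the semisimple character sheaves in the largest unipotent family of $G$, under \emph{truncated} convolution, form the category of modules over the double of $\ku\Sn_n$. That double is the Cartan part of $D(V)$. Our main result, Theorem \ref{thm:main}, says that the rest of $D(V)$ appears when one stops truncating. Let $\cD^{ev}$ be the graded derived category of this family, modulo the lower families. There is a fully faithful functor
\[
\Phi:\cD^{ev}\longrightarrow D^b\big(\text{graded $D(V)$-modules}\big)
\]
which takes the simple character sheaves bijectively to the Verma modules. On cohomology, it turns convolution and its braiding into the tensor product and its braiding, up to Koszul signs.

Thus all homomorphisms and higher extensions between Verma modules can be computed on $G$. The graded decomposition numbers, and hence the characters of the simple modules, are the multiplicities of character sheaves in the summands of certain complexes induced from the flag variety (Corollary \ref{cor:characters}). This answer is geometric; we do not turn it into a closed combinatorial formula. In degree $-1$ it reduces to the character table of the Weyl group (Corollary \ref{cor:degree one}).

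The proof has two parts. First we build a fibre functor with values in $D(V)$-modules. Here we adapt Adams's Hopf algebra of cooperations, in the braided form due to \v Severa \cite{Se}. The second part is the heart of the matter: we show that this functor is representable and that $D(V)$ accounts for \emph{all} its endomorphisms.

There is some related earlier work. The roles of the double of a finite group in Lusztig's theory and in the theory of Nichols algebras are both surveyed in \cite{CCC}. Bonnaf\'e and Rouquier \cite{BR} obtained the Fourier matrices of cyclic reflection groups from doubles of Taft algebras. Nichols algebras are described by perverse sheaves on configuration spaces in \cite{KS}, and the three algebras above are related to prehomogeneous vector spaces in \cite{Ch}.

Section \ref{sec:prelim} fixes the notation and lists the results that we quote. Section \ref{sec:general} constructs the fibre functor, for any reductive group and any family, and proves that it is representable. Section \ref{sec:symmetric} specializes to the three families above. Section \ref{sec:main} states and proves the equivalence.

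\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
The ground field is $\ku=\overline{\mathbb Q}_\ell\simeq\mathbb C$. We use \cite{Mo,HS} for Hopf algebras. In particular, a finite-dimensional connected graded braided Hopf algebra is free over its graded Hopf subalgebras, and its top component is one-dimensional and lies in every non-zero ideal. Results on Hopf algebras apply to Hopf superalgebras after adjoining the parity operator.

\subsection{Small quantum groups}
Let $\Gamma$ be a finite group, $D(\Gamma)$ its double, and $V\in\yd$ with $\dim\BV(V)<\infty$. We recall from \cite[\S3]{GV} that the double of $\BV(V)\#\ku\Gamma$ has a triangular decomposition
\[
D(V)=\BV(V)\ot D(\Gamma)\ot\BV(\overline V),\qquad \deg V=-1,\quad \deg\overline V=1 .
\]
The Verma module $\fM(\lambda)=\BV(V)\ot\lambda$ is induced from a simple $D(\Gamma)$-module $\lambda$ on which $\overline V$ acts by zero. We write $\{k\}$ for the shift that raises degrees by $k$. The word \emph{weight} is reserved for Frobenius weights.

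\subsection{Graded sheaves}
Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$, with $p>5$ and $p\neq\ell$. Let $\cB$ be its flag variety, $\nu=\dim\cB$, $r$ its rank, $W$ its Weyl group and $\fh$ the reflection representation of $W$.

We use the graded sheaves of Ho and Li \cite{HL}. They form dg categories with the six operations, a perverse t-structure and Tate twists $(k/2)$. The morphisms between mixed complexes are the weight zero parts of the geometric morphisms. Hence, by \cite[5.1.15]{BBD}, simple perverse sheaves $P,P'$ of weights $w,w'$ satisfy
\begin{equation}\label{eq:BBD}
\Hom(P,P'[i])=0\quad\text{unless}\quad 0\leq i\leq w-w'.
\end{equation}
We write $\Hom^*$ for the sum over all shifts and twists of the target, and we put $\langle K,K'\rangle=\sum_i(-1)^i\dim\Hom(K,K'[i])$.

Let $\cG$ be the category of graded constructible complexes on $G$ which are equivariant for conjugation. Convolution with compact supports $*$ makes it a braided monoidal category, with braiding $c$ and unit the skyscraper $\delta$. The functor $-*K$ has the right adjoint $\iHom(K,-)=\mathbb D(\mathbb D(-)*\iota^*K)$, where $\iota$ is the inversion \cite{BD}.

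Let $(\cH,\bullet)$ be the Hecke category of $G$-equivariant graded complexes on $\cB\times\cB$. It is rigid, and its duality $X\mapsto X^\vee$ takes the simple object indexed by $z\in W$ to a shift and twist of the one indexed by $z^{-1}$. The correspondence $G\xleftarrow{\pi}G\times\cB\xrightarrow{f}\cB\times\cB$, with $f(g,x)=(x,gx)$, defines a monoidal functor $\zeta=f_!\pi^*:\cG\to\cH$ with right adjoint $\Psi=\pi_*f^!$. Equivariance and base change give
\begin{equation}\label{eq:projection}
\zeta K\bullet X\simeq X\bullet\zeta K,\qquad \Psi(X)*K\simeq\Psi(X\bullet\zeta K).
\end{equation}
We regard $\cH$ as a $\cG$-module and write $K*X=\zeta K\bullet X$.

\subsection{Character sheaves}\label{subsec:facts}
Fix a two-sided cell $\bc$ of $W$. Let $a$ be the value of Lusztig's $a$-function on $\bc$ and put
\[
N=2a+r.
\]
Cells are ordered so that the constant sheaves lie in the lowest one; thus $a$ increases on lower cells. Let $\cG_{\preceq}$ and $\cG_{\prec}$ be the thick subcategories generated by the twists of the unipotent character sheaves in the cells $\preceq\bc$ and $\prec\bc$. Define $\cH_\preceq$ and $\cH_\prec$ in the same way.

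For a simple perverse sheaf $P$ of weight $0$, the associated \emph{normalized} object is $P[N](N/2)$ in $\cG_\preceq$, and $P[a-\nu]((a-\nu)/2)$ in $\cH$. If $A$ is normalized, we say that $A[-i](-w/2)$ has \emph{degree} $i$ and \emph{weight} $w$. Let $\cC\subset\cG$ and $\cA\subset\cH$ be the categories of finite sums of normalized objects in the cell $\bc$. We quote the following facts.

\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item\label{L1} The categories $\cG_\preceq$ and $\cG_\prec$ are stable under $\mathbb D$, $\iota^*$ and convolution with unipotent character sheaves. The categories $\cH_\preceq$ and $\cH_\prec$ are ideals stable under duality. The functors $\zeta$ and $\Psi$ respect these subcategories \cite[\S\S1--4]{L2}.

\item\label{L2} Let $A,A'\in\cC$ and $L,L'\in\cA$. Every constituent in $\bc$ of $A*A'$, $\zeta A$ or $L\bullet L'$ has weight $w$ and degree $i$ with $w\leq i\leq0$. The parts of weight zero define monoidal structures $\ot$ on $\cC$ and $\cA$, called truncated convolutions, and a monoidal functor $\cC\to\cA$ \cite[\S\S2--5]{L2}.

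\item\label{L3} The category $\cA$ is multi-fusion, and this functor identifies $\cC$ with the centre of $\cA$ \cite[\S9]{L2}. The half-braiding is the truncation of the first isomorphism in \eqref{eq:projection}. For $X=\zeta K'$ that isomorphism is the image of the braiding of $\cG$, so the equivalence is braided. If the group $\Gamma$ attached to $\bc$ is $\Sn_3$, $\Sn_4$ or $\Sn_5$, then the centre of $\cA$ is $\yd$ \cite{BFO1}.

\item\label{L4} The twists of the normalized simple objects of $\cG_\preceq$ are orthonormal for $\langle\,,\rangle$. This is the orthogonality of characteristic functions \cite[\S25]{L1}, applied over all finite extensions of a field of definition.

\item\label{L5} The normalized summands $A_E$ of the Grothendieck--Springer sheaf are indexed by $E\in\Irr W$, with the constant sheaf indexed by the sign. The space $\Hom(\delta,A_E[i](k))$ vanishes unless $i=2k$, and then it has dimension $[S^{a+k}\fh:E]$. The other unipotent character sheaves have zero costalk at $1$, by cleanness. The representations $E$ with $A_E$ in a given cell $\bc'$ form a family, and they do not occur in $S^j\fh$ for $j<a(\bc')$ \cite{L1,Ca}.
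\end{enumerate}

We write $\cF$ for the family of $\bc$ and $R$ for the unit object of $\cC$.

\section{The general framework}\label{sec:general}

Consider the Verdier quotients $\cD=\cG_\preceq/\cG_\prec$ and $\cN=\cH_\preceq/\cH_\prec$. Let $\cD^+$ be the full subcategory of $\cG/\cG_\prec$ formed by $\cD$ and $\delta$. By \ref{L1}, it is a braided monoidal category acting on $\cD$ and $\cN$, and the adjunction between $-*K$ and $\iHom(K,-)$, for $K\in\cD$, descends to it.

\subsection{Weight truncation}
By \eqref{eq:BBD}, there are no morphisms in $\cG_\preceq$ from objects of weights $\leq k$ to objects of weights $>k$. Hence there are exact functors and functorial triangles
\[
w_{\leq k}K\to K\to w_{>k}K,
\]
as in Morel's weight truncation \cite{Mor}. Each $\gr_kK=w_{\geq k}w_{\leq k}K$ is a direct sum of shifts of simple objects of weight $k$. These functors preserve $\cG_\prec$, so they descend to $\cD$ with the same properties. The same holds for $\cH$ and $\cN$.

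Let $\Cb$ be the category of objects of $\cC$ graded by degree and weight. Its braiding includes the Koszul sign for the degree. We obtain cohomological functors
\[
F=\textstyle\bigoplus_k\gr_k:\cD\to\Cb,\qquad F:\cN\to\cA^{\bullet\bullet}.
\]
By \ref{L2}, the convolution of objects of weights $\leq k$ and $\leq l$ has weights $\leq k+l$. The maps
\[
\gr_kK\ot\gr_lK'=\gr_{k+l}(w_{\leq k}K*w_{\leq l}K')\to\gr_{k+l}(K*K')
\]
define a natural morphism $F(K)\ot F(K')\to F(K*K')$ for $K\in\cD$ and $K'$ in $\cD$ or $\cN$. It is associative and compatible with the braidings.

\begin{lema}\label{le:vanishing}
The following hold in $\cD^+$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $K\in\cD$ has weights $>0$, then $\Hom(\delta,K)=0$.
\item There are no non-zero morphisms from objects of weight $k$ to objects of weight $k-1$.
\item If $K\in\cD$ has weights $\geq k$, then so does $\iHom(R,K)$.
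\end{enumerate}
\end{lema}

\begin{proof}
(a) In $\cG$ this follows from \ref{L5}. In the quotient, represent a morphism by a roof $\delta\to K'\leftarrow K$ and replace $K'$ by $w_{>0}K'$.

(b) For simple normalized $A,A'\in\cG_\preceq$, only $i=1$ can contribute to $\langle A,A'(1/2)\rangle$, by \eqref{eq:BBD}. So the claim holds in $\cG_\preceq$ by \ref{L4}. In the quotient, the middle term of a roof can be truncated to the weights $k-1$ and $k$, and then it splits.

(c) The piece of lowest weight of $\iHom(R,K)$, say $X$, maps non-trivially to it. Hence $\Hom(X*R,K)\neq0$, and the weight of $X$ is at least $k$.
\end{proof}

\subsection{The algebra $R$}
Let $m:R*R\to\gr_0(R*R)=R$ be the projection. It is associative and commutative, because a morphism $R*\dots*R\to R$ is determined by its effect on $\gr_0$.

\begin{lema}\label{le:unit}
There is $u:\delta\to R$ which makes $R$ a commutative algebra in $\cD^+$. For $Y$ in $\cD$ or $\cN$, the map $F(u*Y)$ is the structure map $R\ot F(Y)\to F(R*Y)$.
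\end{lema}

\begin{proof}
The object $\iHom(R,R)$ has weights $\geq0$. For $X$ of weight zero we have $\Hom(X*R,R)=\Hom(X,R)$. So the adjoint of $m$ identifies $R$ with $w_{\leq0}\iHom(R,R)$. By Lemma \ref{le:vanishing}(a), the adjoint $\delta\to\iHom(R,R)$ of $\id_R$ factors through a morphism $u:\delta\to R$. This says that $m(u*R)=\id_R$.

By naturality, it suffices to prove the last claim for $Y$ in $\cC$ or $\cA$. Writing $Y=R\ot Y$ and using associativity reduces it to $Y=R$, which was just done.
\end{proof}

In particular, every object $Y$ of $\cC$ or $\cA$ is an $R$-module via $R*Y\to\gr_0(R*Y)=Y$. Modules are always understood in the homotopy category.

\begin{lema}\label{le:kunneth}
The action maps induce isomorphisms
\begin{enumerate}[label=\rm(\alph*)]
\item $F(M)\ot F(R*Y)\simeq F(M*Y)$, for a right $R$-module $M\in\cD$ and $Y$ in $\cD$ or $\cN$;
\item $F(K*R)\ot F(X)\simeq F(K*X)$, for $K\in\cD^+$ and a left $R$-module $X$ in $\cD$ or $\cN$.
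\end{enumerate}
\end{lema}

\begin{proof}
(a) Put $T(A)=F(A*Y)$ for $A\in\cC$. The maps
\[
A'\ot T(A)\to F(A'*A*Y)\to T(A'\ot A)
\]
make $T$ a lax $\cC$-module functor, which is unital by Lemma \ref{le:unit}. Over a rigid category, such a functor is strong \cite[Lemma 2.10]{DSS}. This proves the claim when $M$ has a single weight, since then its module structure is the canonical one.

In general, let $k$ be the largest weight of $M$. As $-*R$ does not raise weights, $w_{<k}M\to M\to\gr_kM$ are morphisms of modules, and $F$ takes them to a short exact sequence. The claim for $\gr_kM$ implies that $F(M*Y)\to F(\gr_kM*Y)$ is onto. So $F(-*Y)$ also gives a short exact sequence, and we conclude by induction and the five lemma.

(b) For $X=R*Y$ this is (a) with $M=K*R$. In general, $R*R*X\rightrightarrows R*X\to X$ is a diagram of modules which is a split coequalizer of objects. Both sides of (b) preserve split coequalizers.
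\end{proof}

\subsection{The fibre functor}
Define
\[
\omega(K)=F(K*R)\quad(K\in\cD^+),\qquad B=\omega(R).
\]
The object $K'*R$ is a left $R$-module via $c_{R,K'}$. So Lemma \ref{le:kunneth}(b) gives isomorphisms $\omega(K)\ot\omega(K')\simeq\omega(K*K')$, and $\omega:\cD^+\to\Cb$ is monoidal.

\begin{prop}\label{prop:YD}
The object $B$ is a Hopf algebra in $\Cb$, with weights $\leq0$ and weight zero part $R$. The functor $\omega$ lifts to a braided monoidal functor from $\cD^+$ to right Yetter--Drinfeld modules over $B$. For $A\in\cC$, the comodule $\omega(A)$ is the cofree comodule $A\ot B$.
\end{prop}

\begin{proof}
\emph{The coaction} (compare \cite{Se}). Put $\omega_2(K)=F(K*R*R)$. This functor is lax monoidal: one moves each copy of $R$ in the first factor to the right, by means of $c$, until it meets its partner in the second factor, and applies $m$. The algebra $\omega_2(\delta)$ is $B$. Inserting $u$ in the last or in the middle position gives monoidal transformations $j,d:\omega\to\omega_2$. By Lemma \ref{le:kunneth}, $j$ followed by right multiplication by $B$ is an isomorphism $\kappa:\omega(K)\ot B\to\omega_2(K)$.

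On the image of $j$, left multiplication by $B$ equals the braiding of $\Cb$ followed by right multiplication. Indeed, the two braids differ by one crossing of two copies of $R$ which are then multiplied. Hence $\kappa$ is monoidal for the braided tensor product, and so is
\[
\varrho=\kappa^{-1}d:\omega(K)\to\omega(K)\ot B .
\]
Insertions of $u$ in different positions commute, so $\varrho$ is coassociative, with counit $\e=F(m)$. Taking $K=R$ shows that $B$ is a bialgebra. It is connected by \ref{L2}, hence a Hopf algebra.

The map $F(K*u)$ sends $F(K)$ to the coinvariants of $\omega(K)$. For a right module $M$, the isomorphism of Lemma \ref{le:kunneth}(a) is the composite
\begin{equation}\label{eq:cofree}
F(M)\ot B\to\omega(M)\ot\omega(R)\to\omega(M*R)\to\omega(M).
\end{equation}
These are comodule maps, which proves the last assertion.

\emph{The action.} Let $\sigma_{K,X}:\omega(K)\ot\omega(X)\to\omega(X)\ot\omega(K)$ be induced by $c_{K,X}$, and put
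\[
\alpha=(\e\ot\id)\sigma_{K,R}:\omega(K)\ot B\to\omega(K).
\]
The map $\sigma_{K,X}$ differs from the braiding $c$ of $\Cb$ by the double braiding of $K$ with the copy of $R$ in $X*R$. So the two agree on $\omega(K)\ot F(X)$. By naturality and the hexagon axiom, \eqref{eq:cofree} then identifies $\sigma_{K,M}$ with $(\id\ot\sigma_{K,R})(c\ot\id)$.

Take $M=X*R$. Under \eqref{eq:cofree}, the map $\omega(X*u)$ becomes $\varrho$, which is split by $\id\ot\e$. Naturality of $\sigma$ with respect to $X*u$ gives
\begin{equation}\label{eq:braiding}
\sigma_{K,X}=(\id\ot\alpha)(c\ot\id)(\id\ot\varrho).
\end{equation}
Naturality with respect to $u$ and $m$, together with the hexagon for $\sigma_{K,R*R}$, shows that $\alpha$ is an action. The hexagon for $\sigma_{K*K',R}$ shows that the action on a tensor product is the diagonal one. Finally, $\sigma_{K,R}$ is a comodule map. Composing this identity with $\e$ gives the Yetter--Drinfeld condition, and \eqref{eq:braiding} is the Yetter--Drinfeld braiding.
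\end{proof}

Let $t$ be the class of the twist $(1)$. For $X\in\Cb$, let $[X]\in K_0(\cC)[t^{\pm1/2}]$ be its Euler characteristic with respect to the degree.

\begin{lema}\label{le:euler}
The Hopf algebra $B$ has no component of weight $-1$, and
\begin{equation}\label{eq:euler}
[B]^{-1}=\sum_{E\in\cF}\ \sum_{k\geq0}\ [S^{a+k}\fh:E]\;t^k\,[A_E].
\end{equation}
\end{lema}

\begin{proof}
Let $Y=\gr_{-1}(R*R)$. The maps $u*R$ and $m$ split off $R$ from $R*R$, and the complement has weights $\leq-1$. So there is $\varphi:R*R\to Y$ which is the identity on $\gr_{-1}$ and satisfies $\varphi(u*R)=0$. Its adjoint factors through a map $\varphi':R\to Z=w_{\leq0}\iHom(R,Y)$. By Lemma \ref{le:vanishing}, we have $\varphi'u=0$ and $Z=\gr_{-1}Z\oplus\gr_0Z$, and $\varphi'$ lands in $\gr_0Z$. A non-zero map $R\to\gr_0Z$ is a split monomorphism, and $u\neq0$. Hence $\varphi'=0$ and $Y=0$.

Next, \ref{L4} gives $\langle\delta,Z\rangle=\sum_A\langle\delta,A\rangle\langle A,Z\rangle$ for $Z\in\cG_\preceq$, where $A$ runs over the twists of the normalized simple objects. Take $Z=\iHom(R,A')$, with $A'$ such an object in $\bc$. Then
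\[
\langle R,A'\rangle=\sum_A\langle\delta,A\rangle\langle A*R,A'\rangle .
\]
Only the $A$ in $\bc$ contribute, and for them $F(A*R)=A\ot B$. Now \eqref{eq:euler} follows from \ref{L5}.
\end{proof}

\subsection{Representability}

\begin{lema}\label{le:J}
For $L'\in\cA$ there is $J_{L'}\in\cH$ with $\Hom(X,J_{L'})\simeq\Hom(\gr_0X,L')$, naturally in $X\in\cH$.
\end{lema}

\begin{proof}
We may assume that $L'$ is simple. Consider the perverse sheaves on $\cB$ which are constructible for the Bruhat stratification. The injective hull of the simple object corresponding to $L'$ has a mixed structure, and there are no higher extensions into it in the derived category \cite[\S\S3.3, 4.4]{BGS}. Apply to it the right adjoint of the functor that forgets equivariance for the maximal torus, and normalize.

The result $J$ satisfies $\Hom^*(L',J)=\Hom(L',J)=\ku$, and $\Hom^*(L,J)=0$ for all other normalized simple $L\in\cH$. Therefore $J$ has weights $\geq0$ and $\gr_0J=L'$. The map $\gr_0:\Hom(X,J)\to\Hom(\gr_0X,L')$ is bijective on the shifts and twists of simple objects, hence always.
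\end{proof}

\begin{prop}\label{prop:Q}
For each $Y\in\Cb$ there is $Q_Y\in\cG_\preceq$ such that $\Hom(\cG_\prec,Q_Y)=0$ and
\[
\Hom(K,Q_Y)\simeq\Hom(\omega(K),Y),\quad\text{naturally in }K\in\cD^+.
\]
For $A\in\cC$, the object $Q_A\in\cD$ has weights $\geq0$, and
\[
\gr_0Q_A=A,\qquad[\omega(Q_A)]=[A\ot B^*\ot B].
\]
\end{prop}

\begin{proof}
Let $X\in\cH_\preceq$ be a left $R$-module in $\cN$, and let $L'\in\cA$. By adjunction and Lemmas \ref{le:J} and \ref{le:kunneth}(b),
\begin{equation}\label{eq:represent}
\Hom\big(K,\Psi(J_{L'}\bullet X^\vee)\big)\simeq\Hom(K*X,J_{L'})\simeq\Hom\big(\omega(K)\ot F(X),L'\big).
\end{equation}
The middle term vanishes for $K\in\cG_\prec$. So the left side is the same in $\cG$ and in $\cD^+$.

Take $X=L\in\cA$. The right side is $\Hom(\omega(K),Y)$ for an object $Y\in\cC$, which contains a given simple $A$ as soon as $L'=A\ot L\neq0$. Idempotents split in $\cG_\preceq$, since it has a bounded t-structure. Passing to summands, shifts, twists and sums, we get all the $Q_Y$.

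Let $A'$ be a shift and twist of a simple object of $\cC$. Then
\[
\Hom(A',Q_A)=\Hom(A'\ot B,A).
\]
This vanishes if $A'$ has negative weight, and equals $\Hom(A',A)$ if $A'$ has weight zero. The claims on weights follow. By \ref{L4}, the same formula gives $[F(Q_A)]=[A\ot B^*]$. Finally, $[\omega(K)]=[F(K)][B]$ for all $K\in\cD$.
\end{proof}

\section{The symmetric groups framework}\label{sec:symmetric}

From now on, $G$ and $\cF$ are as in one of the rows of the following table, and $\Gamma=\Sn_n$. By \ref{L3} we identify $\cC$ with $\yd$.
\[
\begin{array}{c|c|c|c|c|c|c}
G & n & a & N & |\Irr\cC| & E_0 & E_1\\ \hline
G_2 & 3 & 1 & 4 & 8 & \phi_{2,1} & \phi_{2,2}\\
F_4 & 4 & 4 & 12 & 21 & \phi_{12,4} & \phi_{16,5}\\
E_8 & 5 & 16 & 40 & 39 & \phi_{4480,16} & \phi_{7168,17}
\end{array}
\]

\subsection{The three families}
We take the following from \cite[Chapter 13]{Ca}. The family $\cF$ and its members $E_0$ and $E_1$ are stable under tensoring with the sign. The special representation $E_0$ occurs in $S^a\fh$, and $E_1$ occurs in $S^{a+1}\fh$. Their labels in Lusztig's parametrization are $x_0=(1,1)$ and $x_1=(g_2,1)$, where $g_2$ is a transposition.

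We shall need that
\begin{equation}\label{eq:dim}
\dim A_{E_1}=\tbinom n2\quad\text{in }\yd .
\end{equation}
This dimension is the spectral radius of $A_{E_1}$ on $K_0(\cA)$, the asymptotic Hecke algebra of $\bc$. By the multiplicity formula \cite[Theorem 23.1]{L1} and the orthogonality relations in that algebra, the eigenvalues are $\pm\{x_1,x\}/\{x_0,x\}$. Here $\{\,,\}$ is the Fourier pairing and $x$ runs over the labels of $\cF$. The largest absolute value is attained at $x=x_0$, and it is the number of transpositions.

\subsection{The Nichols algebras}
Let $\cV_n$ be the set of simple objects of $\yd$ induced from a linear character $\chi$ of the centralizer of $g$ with $\chi(g)=-1$. Here $g$ is a transposition or, if $n=4$, also a $4$-cycle. These objects are self-dual. For $V\in\cV_n$, the Hilbert series of $\BV(V)$ is
\[
(2)_t^2(3)_t,\qquad(2)_t^2(3)_t^2(4)_t^2,\qquad(4)_t^4(5)_t^2(6)_t^4
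\]
for $n=3,4,5$, where $(k)_t=1+t+\dots+t^{k-1}$; see \cite{FK,MS,AG} and the table in \cite{HLV}. The last one was obtained by computer. We only use that the top degree is $N$.

The elements of $\cV_n$ are conjugate under braided autoequivalences of $\yd$. For the two modules $V',V''$ on transpositions this is the twist of \cite{Ve}. For $n=4$ there is an autoequivalence which moves $\operatorname{Rep}\Sn_4$ \cite{NR}. It takes the standard representation to a three-dimensional object supported on double transpositions. The $S$-matrix entries of $V'$ and $V''$ with the former object are equal, while those with the latter are opposite and non-zero. So this autoequivalence does not preserve $\{V',V''\}$. It does preserve $\cV_4$, which by the next proof consists of the six-dimensional simple objects with odd support and finite-dimensional Nichols algebra. Hence the choice of $V\in\cV_n$ is immaterial.

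Write $|g|$ for the parity of $g\in\Gamma$. For $X\in\yd$, let $\tau X$ be $X$ with the action of $h$ on $X_g$ multiplied by $(-1)^{|g||h|}$. Then $\tau$ is a monoidal autoequivalence, and it multiplies the braiding on $X_g\ot X'_{g'}$ by $(-1)^{|g||g'|}$.

\begin{lema}\label{le:nichols}
Let $U$ be $A_{E_1}$ placed in degree $-1$ and weight $-2$. Then $\tau A_{E_1}\in\cV_n$, and $B$ is the Nichols algebra of $U$ in $\Cb$.
\end{lema}

\begin{proof}
By \eqref{eq:euler}, $A_{E_1}$ has negative multiplicity in the coefficient of $t$ in $[B]$. So it occurs in weight $-2$ and in odd degree, and this degree is $-1$ by \ref{L2}. As $B$ vanishes in weight $-1$, the subobject $U$ is primitive. Hence $\BV(U)$ is finite-dimensional.

By \eqref{eq:dim}, $A_{E_1}$ is induced from a linear character and supported on transpositions or, for $n=4$, on $4$-cycles, with one possible exception. The exception is the object with $n=4$ induced from the two-dimensional representation of the centralizer of a double transposition. That element acts by $-1$, so $U$ would contain a vector of self-braiding $+1$, which is impossible.

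Thus the support is odd, and $U$ has the same braiding as $\tau A_{E_1}$. By \cite[Lemma 2.2]{AZ}, if $g$ is conjugate to $g^{-1}$ and the Nichols algebra is finite-dimensional, then $g$ acts by $-1$ on the component of degree $g$. So $\tau A_{E_1}\in\cV_n$.

Now view \eqref{eq:euler} as an identity of rational functions of $t$. The coefficient of $[A_E]$ is $t^{-a}P_E(t)/\prod_i(1-t^{d_i})$, where $P_E$ is the fake degree and the degrees $d_i$ of $W$ add up to $\nu+r$. As $\cF$ is stable under the sign, the largest degree of a $P_E$ with $E\in\cF$ is $\nu-a$. So the right side has degree $-2a-r=-N$. The extreme component of $B$ is an invertible object, hence it has weight $-2N$.

The Hopf subalgebra generated by $U$ maps onto $\BV(U)$, so it also reaches weight $-2N$. By freeness it is all of $B$. The kernel of $B\to\BV(U)$ misses the extreme component, so it is zero.
\end{proof}

\subsection{The Drinfeld double}\label{subsec:double}
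Let $V=\tau A_{E_1}$. By \cite{Be} and \cite[Chapter 12]{HS}, the Yetter--Drinfeld modules over $B$ in $\Cb$ are the bigraded modules over the Drinfeld double
\[
\fD=\BV(U^*)\ot D(\Gamma)\ot\BV(U)
\]
of the Hopf superalgebra $\BV(U^*)\#\ku\Gamma$. The coaction of $B$ corresponds to the action of $\BV(U^*)$.

The algebra $\fD$ is concentrated in the bidegrees (degree, weight) $=(-k,-2k)$, and we give it the $\Z$-grading by $k$. Accordingly, we put $K\langle k\rangle=K[k](k)$ for $K\in\cD$.

The only difference between $\fD$ and $D(V)$ is the sign rule. Consider the graded modules in which the component of degree $k$ is supported on permutations of parity $k$. On these, $\tau$ is a braided equivalence from $\fD$-modules to $D(V)$-modules. On both sides, every graded module is uniquely a sum $X\oplus X'\{1\}$ with $X,X'$ of this kind. We thus identify the abelian categories of graded modules over $\fD$ and $D(V)$, together with their Verma modules.

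\section{Verma modules and characters of simple $D(V)$-modules}\label{sec:main}

Let $\cD^{ev}$ be the triangulated subcategory of $\cD$ generated by the $A(k)$ with $A\in\cC$ and $k\in\Z$.

\begin{theorem}\label{thm:main}
Let $n\in\{3,4,5\}$ and $V\in\cV_n$. There are an exact functor $\Phi$, from $\cD^{ev}$ to the bounded derived category of finite-dimensional graded $D(V)$-modules, and a bijection $A\mapsto\lambda_A$, from the character sheaves in $\bc$ to the simple $D(\Sn_n)$-modules, with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item $\Phi(A\langle k\rangle)\simeq\fM(\lambda_A)\{N+k\}$.
\item $\Phi$ is an equivalence onto the triangulated subcategory generated by the graded Verma modules. In particular,
\[
\Ext^j\big(\fM(\lambda_A),\fM(\lambda_{A'})\{k\}\big)\simeq\Hom_{\cD}\big(A,A'[j+k](k)\big).
\]
\item The total cohomology of $\Phi$ is the braided monoidal functor $\omega$. It restricts to an equivalence, compatible with products and braidings, from the extension closure of the objects $A\langle k\rangle$ onto the graded $\fD$-modules with a Verma filtration.
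\end{enumerate}
\end{theorem}

\begin{proof}
In \S\ref{subsec:End} we show that $\fD$ is the full endomorphism algebra of $\omega$. In \S\ref{subsec:ff} we use this to define $\Phi$ with cohomology $\omega$, and Lemma \ref{le:ff} proves (a) and full faithfulness. This gives (b). Part (c) follows from (b) and Proposition \ref{prop:YD}. The extension closure is stable under convolution because $F(A*A')\simeq A\ot B\ot A'$.
\end{proof}

Recall that the $Q_A$ are summands of the explicit complexes $\Psi(J_{L'}\bullet L^\vee)$ on $G$.

\begin{cor}\label{cor:characters}
There is a bijection $\fL\mapsto Q(\fL)$ from the simple graded $D(V)$-modules to the indecomposable summands of the complexes $Q_A\langle k\rangle$, both up to isomorphism, such that in $K_0(\cG_\preceq)$
\[
[Q(\fL)]=\sum_{A\in\Irr\cC}\ \sum_{k\in\Z}\ \big[\fM(\lambda_A)\{N+k\}:\fL\big]\;[A\langle k\rangle].
\]
\end{cor}

The matrix of these multiplicities is unitriangular with respect to the grading. Since $\fM(\lambda)=\BV(V)\ot\lambda$, its inverse gives the graded characters of all simple $D(V)$-modules.

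\begin{cor}\label{cor:degree one}
Let $E,E'\in\cF$. The multiplicity of $\lambda_{A_E}$ in the space of vectors of degree $-1$ in $\fM(\lambda_{A_{E'}})$ that are killed by $\overline V$ is $[E\ot\fh:E']$.
\end{cor}

For $G_2$, this links $\phi_{2,2}$ with each of $\phi_{2,1}$, $\phi'_{1,3}$ and $\phi''_{1,3}$. This is consistent with \cite{PV}, where the four non-projective simple modules are all composition factors of one Verma module. Both corollaries are proved in \S\ref{subsec:cor}.

\subsection{The endomorphisms of the fibre functor}\label{subsec:End}
We compose $\omega$ with the forgetful functor to bigraded vector spaces and keep the same name. Let $Q=Q_Y$ for the coregular module $Y=D(\Gamma)^*$, so that
\[
\Hom^*(K,Q)\simeq\omega(K)^*,\qquad K\in\cD^+.
\]
Let $\fE$ be the bigraded algebra of natural endomorphisms of $\omega$ which are compatible with twists and, under the sign rule, with shifts. By Yoneda's lemma, $\fE$ is finite-dimensional and $\omega(Q)\simeq\fE^*$ as $\fE$-modules. Passing to summands and sums, we also get
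\begin{equation}\label{eq:yoneda}
\Hom^*(K,Q_Y)\simeq\Hom^*_{\fE}(\omega(K),\omega(Q_Y))\quad\text{for all }K\in\cD^+,\ Y\in\Cb .
\end{equation}
Yoneda's lemma in two variables identifies the endomorphisms of $\omega\ot\omega$ with $\fE\ot\fE$. As $\omega$ is monoidal, $\fE$ is a super bialgebra, whose counit is the action on $\omega(\delta)=\ku$. Proposition \ref{prop:YD} gives a bigraded bialgebra map $\fD\to\fE$.

We do not know that the objects of $\cD^+$ have duals, so the existence of an antipode needs an argument. The following criterion is in the spirit of \cite{AMS}; we include a proof.

\begin{lema}\label{le:antipode}
Let $H$ be a finite-dimensional (super) bialgebra, and let $H\oslash H$ be the quotient of $H\ot H$ by $\Delta(\ker\e)(H\ot H)$. If $\dim H\oslash H=\dim H$, then $H$ has an antipode.
\end{lema}

\begin{proof}
We omit the Koszul signs and write $\star$ for the convolution product of $\operatorname{End}H$, with unit $\e$. For $\varphi,\psi\in\operatorname{End}H$, put
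\[
[\varphi,\psi](x)=\varphi(x_{(1)})\oslash \psi(x_{(2)}),\qquad(T\varphi)(x)=x_{(2)}\varphi(x_{(1)}).
\]
Then $[\varphi,\psi]=[T\varphi,\id\star\psi]$ and $T\e=\id$. Since $\id$ is algebraic for $\star$, there are $k\geq0$ and a polynomial $S$ in $\id$ with $\id^{\star k}=\id^{\star(k+1)}\star S$. Hence
\[
[\id,\e]=[T^{k+1}\e,\id^{\star k}]=[T^{k+1}\e,\id^{\star(k+1)}\star S]=[\e,S].
\]
It follows that $x\oslash y=1\oslash S(x)y$. So the map $y\mapsto1\oslash y$ is onto, and it is bijective by hypothesis. Now $1\oslash S(x_{(1)})x_{(2)}=x_{(1)}\oslash x_{(2)}=1\oslash\e(x)$ gives $S\star\id=\e$. Finally, $S$ commutes with $\id$.
\end{proof}

\begin{lema}\label{le:E hopf}
$\fE$ is a Hopf superalgebra.
\end{lema}

\begin{proof}
Fix a simple $L\in\cA$. The $\cC$-module category that it generates has an integral Frobenius--Perron vector, because $\cC$ is integral. So there are $L'\in\cA$ and $e>0$ with
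\[
\dim\Hom(A\ot L,L')=e\dim A\quad\text{for all }A\in\cC .
\]
By \eqref{eq:represent}, $\Psi(J_{L'}\bullet L^\vee)\simeq Q^{\oplus e}$. By \eqref{eq:projection},
\[
Q^{\oplus e}*Q\simeq\Psi(J_{L'}\bullet X^\vee),\quad\text{where}\quad X^\vee=L^\vee\bullet\zeta Q\simeq\zeta Q\bullet L^\vee .
\]
The last expression has two consequences. First, $X\simeq L\bullet X'$ with $X'$ a dual of $\zeta Q$, so $X$ is a left $R$-module. Second, $F(X^\vee)\simeq\omega(Q)\ot F(L^\vee)$ by Lemma \ref{le:kunneth}(b). Forgetting the gradings, we get $F(X)\simeq\omega(Q)^*\ot L$.

Thus \eqref{eq:represent} applies to $X$. It shows that $Q^{\oplus e}*Q$ is of the form $Q_Y$, and that
\[
\dim\Hom^*(\delta,Q^{\oplus e}*Q)=\dim\Hom^*(\omega(Q)^*\ot L,L')=e\dim\fE .
\]
By \eqref{eq:yoneda}, the invariants of $\omega(Q*Q)\simeq\fE^*\ot\fE^*$ have dimension $\dim\fE$. This space is dual to $H\oslash H$ for $H=\fE^{\rm op}$. So $\fE^{\rm op}$ has an antipode by Lemma \ref{le:antipode}. The antipode is bijective by finite-dimensionality, so $\fE$ has one too.
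\end{proof}

\begin{prop}\label{prop:End}
The map $\fD\to\fE$ is an isomorphism.
\end{prop}

\begin{proof}
\emph{Injectivity.} The kernel $I$ is a bigraded bi-ideal. It meets $D(\Gamma)$ trivially, since $\omega(A)$ contains $A$ for each $A\in\cC$. As a coalgebra, $\fD$ is a tensor product of two coradically graded coalgebras. So the first term of its coradical filtration is
\[
D(\Gamma)\oplus U^*D(\Gamma)\oplus UD(\Gamma),
\]
and these summands have different weights.

Suppose $I\neq0$. By the Heyneman--Radford theorem \cite[5.3.1]{Mo}, $I$ meets one of the last two summands in a non-zero Hopf subbimodule. As $U$ is simple, $I$ contains $U$ or $U^*$. Then $I$ contains the braided commutators of $U$ with $U^*$. These lie in $D(\Gamma)$ and are not all zero \cite[\S3.1]{GV}, a contradiction.

\emph{The extreme weights.} The weight filtration of $Q$ gives a spectral sequence from $F(Q)\ot B$ to $\omega(Q)=\fE^*$. By Proposition \ref{prop:Q}, the lowest weight of $F(Q)\ot B$ is $-2N$, and it occurs only in $\gr_0Q\ot B$. So the lowest weight of $\fE^*$ is $-2N$. This component has dimension $|\Gamma|^2$ and lies in a single degree.

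By Lemma \ref{le:E hopf} and the Larson--Sweedler theorem, $\fE\simeq\fE^*$ as bigraded spaces, up to a shift. So the component of highest weight of $\fE^*$ also has dimension $|\Gamma|^2$ and lies in a single degree. In particular, it does not cancel in the Euler characteristic. Since $[\omega(Q)]=[D(\Gamma)^*\ot B^*\ot B]$, its weight is $2N$.

The components of weights $\pm2N$ of $\fD$ have dimension $|\Gamma|^2$ as well. Hence all weights of $\fE/\fD$ lie strictly between $-2N$ and $2N$.

\emph{Surjectivity.} Suppose $\fE/\fD\neq0$. By the Nichols--Zoeller theorem \cite[3.1.5]{Mo} and Krull--Schmidt, it is a faithful $\fD$-module. Let $\Lambda$ be a non-zero left integral of $\fD$, and choose a homogeneous $x\in\fE/\fD$ with $\Lambda x\neq0$.

Right multiplication by $U$ and by $U^*$ kills $\Lambda$, because their elements are nilpotent. Moreover, $\fD$ is free over $\BV(U)$ and over $\BV(U^*)$. So $\Lambda\in\fD v\cap\fD v'$, where $v$ and $v'$ span the top components of these two algebras. Thus $vx$ and $v'x$ are non-zero. Their weights differ by $4N$, which contradicts the previous step.
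\end{proof}

\subsection{The equivalence}\label{subsec:ff}
Let $\mathcal Q$ be the full dg subcategory of $\cG$ with objects $Q\langle k\rangle$, $k\in\Z$. By Proposition \ref{prop:End} and \S\ref{subsec:double}, its morphism complexes have cohomology only in degree zero. So $\mathcal Q$ is quasi-equivalent to the linear category whose modules are the graded $\fD$-modules.

For $K\in\cG_\preceq$, let $\Phi(K)$ be the linear dual of the dg $\mathcal Q$-module $\operatorname{RHom}(K,-)$. This functor kills $\cG_\prec$. Hence it defines an exact functor on $\cD$, with values in the bounded derived category of graded $\fD$-modules. The component of degree $k$ of $H^j\Phi(K)$ is the part of $\omega(K)$ of degree $j-k$ and weight $-2k$. On $\cD^{ev}$ the functor $\omega$ has only even weights, so there the total cohomology of $\Phi$ is $\omega$.

By Yoneda's lemma, $\Phi$ identifies the sums of summands of the $Q\langle k\rangle$ with the graded injective modules. It is also bijective on morphisms from any $K\in\cD$ to shifts of these objects.

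\begin{lema}\label{le:ff}
For $A\in\Irr\cC$ we have $\Phi(A\langle k\rangle)\simeq\fM(\lambda_A)\{N+k\}$, where $\lambda_A=\tau(A\ot B_{top})$ and $B_{top}$ is the extreme component of $B$. The functor $\Phi$ is fully faithful on $\cD^{ev}$.
\end{lema}

\begin{proof}
The cofree comodule $\omega(A)=A\ot B$ is the free $\BV(U^*)$-module generated by $A\ot B_{top}$. This component has the lowest weight, so $U$ kills it. Hence $\omega(A)$ is a Verma module. The map $A\mapsto\lambda_A$ is bijective because $B_{top}$ is invertible.

Fix $K=A\langle k\rangle$. We claim that for all $K'\in\cD$ and $j\in\Z$ the map
\begin{equation}\label{eq:ff}
\Hom(K,K'[j])\to\Hom(\Phi K,\Phi K'[j])
\end{equation}
is bijective. It suffices to treat the twists $A'$ of the simple objects of $\cC$. We use descending induction on the weight of $A'$.

Suppose that $A'$ has larger weight than $K$. Then the left side vanishes. By Frobenius reciprocity, the right side is computed from a minimal projective resolution of the generating component of $\Phi K$ over $D(\Gamma)\BV(U)$. The generators of this resolution have weights at most the lowest weight of $\omega(K)$. All weights of $\omega(A')$ are larger, so the right side vanishes too.

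For the inductive step we use the triangle $A'\to Q_{A'}\to Q'$ given by Proposition \ref{prop:Q}. All weights of $Q'$ exceed that of $A'$, so \eqref{eq:ff} is bijective for $Q'$. If $A'$ has even weight, then \eqref{eq:ff} is bijective for $Q_{A'}$ by Yoneda's lemma. If $A'$ has odd weight, then both sides vanish for $Q_{A'}$, because $\omega(K)$ has even weights and $\omega(Q_{A'})$ has odd weights. The five lemma completes the induction.

The objects $K$ generate $\cD^{ev}$, so $\Phi$ is fully faithful on $\cD^{ev}$.
\end{proof}

\subsection{Proofs of the corollaries}\label{subsec:cor}

\begin{proof}[Proof of Corollary \ref{cor:characters}]
Let $Q(\fL)$ be the summand which $\Phi$ takes to the injective hull of $\fL$. Then $\Hom(A\langle k\rangle,Q(\fL)[j])$ vanishes for $j\neq0$. For $j=0$ its dimension is the multiplicity of $\fL$ in $\fM(\lambda_A)\{N+k\}$. There are no morphisms to shifts of $Q(\fL)$ from lower cells or from simple objects of odd weight. The formula follows from \ref{L4}.
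\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree one}]
By Theorem \ref{thm:main}, the multiplicity is $\dim\Hom_\cD(A_E,A_{E'}\langle1\rangle)$. We check that this space is the same in $\cG$.

Let $A_E\to Z$ be a morphism in $\cG$, where $Z$ has weights $\geq-2$ and $\gr_0Z\in\cG_\prec$. It vanishes on $\gr_0$, so by the proof of Lemma \ref{le:vanishing}(b) it factors through the semisimple object $\gr_{-2}Z$. Applying this to the truncated middle term of a roof shows that every morphism $A_E\to A_{E'}\langle1\rangle$ in $\cD$ comes from $\cG$. Applying it to $Z\in\cG_\prec$ shows that no non-zero such morphism in $\cG$ factors through $\cG_\prec$.

The equivariant Yoneda algebra of the Grothendieck--Springer sheaf is $H^*_T(T)\rtimes W$, where $T$ is a maximal torus acting trivially on itself; see \cite{Li}. Its part of degree one is $\fh\ot\ku W$, and it has weight $2$. Taking isotypic components gives $[E\ot\fh:E']$.
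\end{proof}

\end{document}
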